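\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\mass}{\mathfrak{m}}

\begin{document}
\title{Paneitz operator, negative mass, and connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed manifold of dimension at least $9$ carries a metric with positive Paneitz operator. More precisely, the fourth-order Yamabe invariant is bounded below by a positive constant depending only on the dimension. The metrics are connected sums with many spheres on which the Paneitz operator is positive and has negative mass.
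\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed manifold has positive \emph{Yamabe invariant} exactly when it carries a metric whose conformal Laplacian is positive. This is a strong restriction on the topology: it excludes tori and all other manifolds of nonpositive sectional curvature \cite{SY79,GL83}. In dimension $n\geq 5$, the conformal Laplacian and the scalar curvature have fourth-order counterparts, the \emph{Paneitz operator} $P_g$ and the \emph{$Q$-curvature} \cite{Pan83,Bra85}. The corresponding invariants are
$$Y_4(M,[g]):=\inf_{u\neq 0}\frac{\int_M uP_gu}{\|u\|^2_{L^{2n/(n-4)}}},\qquad \sigma_4(M):=\sup_{[g]}Y_4(M,[g]).$$
The infimum is taken over functions of arbitrary sign, so that $Y_4(M,[g])>0$ means that $P_g$ is positive definite. Every unit volume metric in $[g]$ satisfies $\frac{n-4}{2}\int_M Q\geq Y_4(M,[g])$.

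Positivity of $P_g$ is the usual standing assumption in the variational study of the $Q$-curvature. It is known on a number of Einstein and Kleinian manifolds and on connected sums \cite{XY01,QR06}. The main general criterion comes from the work of M.~Gursky and A.~Malchiodi, and of M.~Gursky, F.~Hang and Y.-J.~Lin (see also \cite{HY16,Li26}):

\begin{theo}[\cite{GM15,GHL16}]
On a closed manifold of dimension $n\geq 6$, a conformal class contains a metric with positive scalar curvature and positive $Q$-curvature if and only if its conformal Laplacian and its Paneitz operator are both positive.
\end{theo}

This leaves the question of which closed manifolds satisfy $\sigma_4>0$. As far as we know, it has remained open even for the torus, on which the flat metric is locally rigid among metrics with $Q\geq0$ \cite{LY16}. We show that from dimension $9$ on there is no obstruction at all:

\begin{theo}\label{main}
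For every $n\geq 9$ there is a constant $\Lambda_n>0$ such that every closed $n$-manifold $M$ satisfies
$$\sigma_4(M)\geq\Lambda_n.$$
In particular, $M$ carries a metric with positive Paneitz operator.
\end{theo}

The reason is the failure of the positive mass theorem. For the Paneitz operator, this theorem has been proved by E.~Humbert and S.~Raulot, by Gursky and Malchiodi, and by Hang and P.~Yang, under hypotheses which include a sign condition on the scalar curvature \cite{HR09,GM15,HY16}. Positivity of $P_g$ alone is not enough:

\begin{theo}\label{negmass}
For every $n\geq 6$ there is a closed Riemannian $n$-manifold $N$ with positive Paneitz operator, which is conformally flat near a point $p$ and has negative mass at $p$. If $n\geq 9$, one can take $N$ diffeomorphic to $\Sph^n$.
\end{theo}

We do not know whether Theorem \ref{main} holds for $5\leq n\leq 8$. In three of these dimensions we obtain a stable version:

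\begin{theo}\label{stable}
For $6\leq n\leq 8$, every closed connected $n$-manifold is a connected summand of a closed manifold with positive Paneitz operator.
\end{theo}

The manifold $N$ is first built on the product of a hyperbolic manifold with a $2$-torus. It is then turned into a sphere by surgeries along long necks. This step follows the method developed for the scalar curvature by M.~Gromov and H.~B.~Lawson, O.~Kobayashi, and B.~Ammann, M.~Dahl and E.~Humbert, from whom we take the model necks \cite{GL80,Kob87,ADH13}. Finally, a copy of $N$ is attached at each point of a fine net in $M$. Spreading a single local deformation over a manifold is an idea of J.~Lohkamp \cite{Loh94}. The copies act together as a positive potential, as small Dirichlet holes do in \cite{RT75}.

The two parts of Theorem \ref{negmass} are proved in Sections \ref{closed} and \ref{surgery}. Theorems \ref{main} and \ref{stable} are proved in Section \ref{sums}.

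\section{The Paneitz operator}

\subsection{Generalities}

Throughout, $n\geq5$ and $\Delta$ is the nonnegative Laplacian. Put $J=\frac{\Scal}{2(n-1)}$, $A=\frac{1}{n-2}(\Ric-Jg)$ and $Q=\Delta J-2|A|^2+\frac n2J^2$. The Paneitz operator is the formally self-adjoint operator whose quadratic form on $C_c^\infty$ is
\begin{equation}\label{form}
E(u)=\int(\Delta u)^2+(n-2)J|\nabla u|^2-4A(\nabla u,\nabla u)+\frac{n-4}{2}Qu^2.
\end{equation}
It is conformally covariant: if $\hat g=\Omega^{4/(n-4)}g$, then $E_{\hat g}(u)=E_g(\Omega u)$.

We use two other expressions for $E$. By Bochner's formula, $E(u)=\int e(u)$, where
$$e(u):=|\nabla^2u|^2+\big(\Ric+(n-2)Jg-4A\big)(\nabla u,\nabla u)+\frac{n-4}{2}Qu^2 .$$
Completing the square in (\ref{form}) gives
\begin{multline}\label{square}
E(u)=\int(\Delta u+\alpha_n\Scal\, u)^2-\frac{4}{n-2}\Ric(\nabla u,\nabla u)\\
-\left(\frac{n\,\Scal^2}{(n-1)^2(n-2)^2}+\frac{(n-4)|\Ric|^2}{(n-2)^2}+\beta_n\Delta\Scal\right)u^2,
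\end{multline}
where $\alpha_n=\frac{n^2-4n+8}{4(n-1)(n-2)}$ and $\beta_n$ depends only on $n$.

We write $\|u\|_{H^2}^2=\int|\nabla^2u|^2+|\nabla u|^2+u^2$, and we denote by $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ the $L^2$ norm and product. On $C_c^\infty$, the norm $\|u\|_{H^2}$ is equivalent to $\|\Delta u\|_2+\|u\|_2$, with constants depending only on $n$ and on a bound for $|\Ric|$.

\begin{defi}
A Riemannian manifold, not necessarily complete, is \emph{$c$-coercive} if $E(u)\geq c\|u\|^2_{H^2}$ for all $u\in C_c^\infty$.
\end{defi}

\begin{lemm}\label{loc}
Given $c,K>0$, there is $\delta>0$ with the following property. Assume that $|\Ric|+|Q|\leq K$, and let $(\chi_j)$ be a finite family of smooth functions with
$$\sum\chi_j^2=1,\qquad \sum\big(|\nabla\chi_j|^2+|\nabla^2\chi_j|^2\big)\leq\delta^2.$$
If each $\chi_j$ is supported in a $c$-coercive open set, then the manifold is $\frac c2$-coercive.
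\end{lemm}

\begin{proof}
By the Leibniz rule we have, pointwise,
\begin{equation}\label{ims}
\Big|e(u)-\sum e(\chi_ju)\Big|\leq C\delta\big(|\nabla^2u|^2+|\nabla u|^2+u^2\big).
\end{equation}
The same estimate holds with the density of the $H^2$ norm in place of $e$.
\end{proof}

We also use Hardy's inequality in the following form. If $\xi$ is a unit vector field with $\mathrm{div}\,\xi\geq s-\delta$, where $s\geq0$ is a constant, then expanding $\int(\xi f+\frac s2f)^2\geq0$ gives
\begin{equation}\label{hardy}
\int|\nabla f|^2\geq\left(\frac{s^2}{4}-\frac{s\delta}{2}\right)\int f^2,\qquad f\in C_c^\infty.
\end{equation}

\subsection{Products with an almost Einstein factor}

\begin{lemm}\label{product}
There are $c,\delta>0$, depending only on $n$, with the following property. Let $m+q=n$ and $\tau\in[0,1]$. Let $Y$ be a Riemannian manifold of dimension $m+1$ such that
$$|\Ric_Y+m\tau g_Y|+|\Delta\Scal_Y|\leq\delta,\qquad \int_Y|\nabla f|^2\geq\left(\frac{\tau m^2}{4}-\delta\right)\int_Yf^2\quad\forall f\in C_c^\infty(Y).$$
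Then $Y\times F$ is $c$-coercive in each of the following cases:
\begin{enumerate}
\item[(a)] $q\geq5$ and $F$ is the unit sphere $\Sph^{q-1}$;
\item[(b)] $q=2$, $\tau=1$ and $F=\R/\pi\Z$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $E_0$ be obtained from (\ref{form}) by replacing $\Ric_Y$ with $-m\tau g_Y$ in the coefficients. Then $|E(u)-E_0(u)|\leq C\delta\|u\|_{H^2}^2$, so it is enough to treat $E_0$. Put $T=\Delta_Y-\tau m^2/4$, so that $\langle Tu,u\rangle\geq-\delta\|u\|_2^2$. We have
$$E_0(u)=\|(T+\Delta_F)u\|_2^2+c_1\langle Tu,u\rangle+c_2\langle\Delta_Fu,u\rangle+c_0\|u\|_2^2$$
for some constants $c_i$, which we now compute.

Let $J_0=\frac{(q-1)(q-2)}{2(n-1)}$. The eigenvalues along $Y$ and $F$ of the tensor $A$ used in $E_0$ are affine in $\tau$. They are $\big(-\frac12,\frac12\big)$ at $\tau=1$ and $\big(\frac{-J_0}{n-2},\frac{q-2-J_0}{n-2}\big)$ at $\tau=0$. Substituting in (\ref{form}), we find
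\begin{align*}
c_1&=\tau\left(\frac{(q-2)^2}{2}+2\right)+(1-\tau)\left(n-2+\frac4{n-2}\right)J_0,\\
c_2&=\tau\,\frac{q(q-4)}{2}+(1-\tau)(q-2)\frac{(q-1)(n^2-4n+8)-8(n-1)}{2(n-1)(n-2)},\\
c_0&=\tau^2\,\frac{q^2(q-4)^2}{16}+\tau(1-\tau)J_0(q-4)\left(\frac{(n-2)q-8}{4}+\frac{q-4}{n-2}\right)\\
&\quad+(1-\tau)^2(n-4)(q-1)(q-2)^2\,\frac{(q-1)(n^3-4n^2+16n-16)-16(n-1)^2}{16(n-1)^2(n-2)^2}.
\end{align*}

In case (a), the coefficients of $\tau$, $1-\tau$, $\tau^2$, $\tau(1-\tau)$ and $(1-\tau)^2$ are all positive. The $c_i$ thus have a positive lower bound on $[0,1]$. For $\delta$ small, $E_0(u)$ then controls $\|(T+\Delta_F)u\|_2^2+\|u\|_2^2$, hence $\|u\|^2_{H^2}$.

In case (b), $(c_1,c_2,c_0)=(2,-2,1)$. On the Fourier mode $\Delta_Fu=\mu u$,
$$E_0(u)=\|Tu\|_2^2+2(\mu+1)\langle Tu,u\rangle+(\mu-1)^2\|u\|_2^2.$$
Since $\mu=0$ or $\mu\geq4$, we have $(\mu-1)^2\geq\frac13(\mu+1)^2$, and the conclusion follows.
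\end{proof}

\section{The mass}

\subsection{Repulsive manifolds}

Let $\kappa=\big(2(n-2)(n-4)|\Sph^{n-1}|\big)^{-1}$. Let $N$ be a closed connected manifold with $P_g>0$, conformally flat near $p$. After a conformal change, $g$ is Euclidean in coordinates $y$ centred at $p$. The solution of $P_gG=\delta_p$ differs from $\kappa|y|^{4-n}$ by a smooth function near $p$. The value $\mass$ of this function at $p$ is the \emph{mass}. Its sign does not depend on the choices made.

Let $\Omega$ be a positive function on $V=N\setminus\{p\}$, equal to $|y|^{4-n}$ near $p$. Near $p$, the metric $\Omega^{4/(n-4)}g$ is Euclidean in the coordinates $x=y/|y|^2$. Up to scaling, $V$ is therefore the union of a compact set and of a Euclidean end $\{|x|\geq1\}$. Conversely, any such $V$ has a conformal compactification $N=V\cup\{p\}$. We put
$$V_r:=V\setminus\{|x|>r\},\qquad \|u\|_V^2:=\int_V|\nabla^2u|^2+\int_{V_2}\big(|\nabla u|^2+u^2\big).$$
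Replacing $V_2$ by a larger $V_r$ gives an equivalent norm. The form $E(u)=\int_Ve(u)$ is bounded for this norm.

\begin{defi}
$V$ is \emph{repulsive} if there is $c>0$ such that $E(u)\geq c\|u\|_V^2$ for every smooth function $u$ which is constant near infinity.
\end{defi}

Note that $\R^n$ is not repulsive, since $E(1)=0$ there.

\begin{prop}\label{repulsive}
$V$ is repulsive if and only if $N$ has positive Paneitz operator and negative mass at $p$.
\end{prop}

\begin{proof}
If $V$ is repulsive, the Sobolev inequality gives $E(v)\geq c\|v\|^2_{L^{2n/(n-4)}}$ on $C_c^\infty(V)$. This inequality is conformally invariant, and $C_c^\infty(N\setminus\{p\})$ is dense in $H^2(N)$. Hence $P_g>0$. We may thus assume $P_g>0$ in both directions.

Let $\mathcal H$ be the completion of $C_c^\infty(V)$ for $\|\cdot\|_V$. For $v\in C_c^\infty(V)$, the quantity $E(v)=E_g(\Omega v)$ controls $\|v\|^2_{H^1(V_2)}$. Moreover $\int|\nabla^2v|^2\leq E(v)+C\|v\|^2_{H^1(V_2)}$. So $E$ is coercive on $\mathcal H$.

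The function $U=G/(\kappa\Omega)$ satisfies $PU=0$ on $V$, and
$$U=1+\frac{\mass}{\kappa}|x|^{4-n}+O(|x|^{3-n}),$$
with the corresponding estimates on derivatives. Thus $U-1\in\mathcal H$, and $E(U,v)=0$ for all $v\in\mathcal H$. Integrating $PU=0$ over $V_r$ and letting $r\to\infty$, we obtain
$$E(U)=E(U,1)=\frac{n-4}{2}\int_VQU=-\frac{\mass}{\kappa^2}.$$
The functions which are constant near infinity are dense in $\R U\oplus\mathcal H$, and $E(aU+v)=a^2E(U)+E(v)$. The result follows.
\end{proof}

\subsection{A model with negative mass}

Consider $\Sph^n\subset\R^{n-1}\times\C$, let $z$ be the last coordinate, and let $\Sigma=\{z=0\}\simeq\Sph^{n-2}$. The manifold $(\Sph^n\setminus\Sigma,|z|^{-2}g_{\Sph^n})$ is isometric to $\Hyp^{n-1}\times\R/2\pi\Z$. Its quotient by $z\mapsto-z$ is
$$Z:=\Hyp^{n-1}\times\R/\pi\Z.$$
The points $p=(0,1)$ and $p'=(0,-1)$ have the same image in $Z$, which we also call $p$.

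\begin{prop}\label{model}
Let $G$ be a solution of $PG=\delta_p$ on $Z$ which lies in $H^2$ outside a small ball around $p$. Then the mass of $G$ at $p$ is negative.
\end{prop}

\begin{proof}
We work on the round sphere. Its Paneitz operator is positive, with Green function $\Gamma_x(y)=\kappa|x-y|^{4-n}$. By conformal covariance, multiplication by $|z|^{(4-n)/2}$ maps $H^2(\Hyp^{n-1}\times\R/2\pi\Z)$ continuously into the closure $\mathcal H_\Sigma$ of $C_c^\infty(\Sph^n\setminus\Sigma)$ in $H^2(\Sph^n)$. We lift $G$ and write
$$|z|^{(4-n)/2}G=\Phi-v,\qquad \Phi:=\Gamma_p+\Gamma_{p'}.$$
Then $v\in H^2(\Sph^n)$ is even in $z$, and $Pv=0$ outside $\Sigma$. Under stereographic projection, $\Gamma_p$ becomes the Euclidean fundamental solution. The mass therefore has the sign of
$$\Gamma_{p'}(p)-v(p)=2^{4-n}\kappa-v(p).$$

Let $\zeta$ be a cut-off function equal to $1$ near $\Sigma$ and to $0$ near $p$ and $p'$. Both $\zeta(\Phi-v)$ and $(1-\zeta)v$ belong to $\mathcal H_\Sigma$, to which $v$ is $E$-orthogonal. Hence
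$$E(v)=E(v,\zeta\Phi)=v(p)+v(p')-\int(1-\zeta)\Phi\,Pv=2v(p).$$

Let $\nu$ be the uniform probability measure on $\Sigma$. Since $\Sigma$ has codimension $2$, the trace on $\Sigma$ is continuous on $H^2(\Sph^n)$, and it vanishes on $\mathcal H_\Sigma$. Thus
$$\int v\,d\nu=\int\Phi\,d\nu=2\kappa\cdot2^{(4-n)/2}.$$
By Newton's theorem in $\R^{n-1}$, we have $\int|x-y|^{3-n}d\nu(y)=1$ for $x\in\Sigma$. Jensen's inequality then gives $\int|x-y|^{4-n}d\nu(y)\leq1$. By the Cauchy--Schwarz inequality for $E$,
$$4\kappa^2\,2^{4-n}=\left(\int v\,d\nu\right)^2\leq E(v)\iint\Gamma_x(y)\,d\nu(x)\,d\nu(y)\leq2\kappa\,v(p).$$
So $2^{4-n}\kappa-v(p)\leq-2^{4-n}\kappa<0$.
\end{proof}

\section{A closed manifold with negative mass}\label{closed}

In this section $n\geq6$ and $k=n-3$. The first part of Theorem \ref{negmass} is contained in the following statement.

\begin{theo}\label{XT}
There are a closed, connected, stably parallelizable hyperbolic manifold $X$ of dimension $n-2$, and a metric on $X\times T^2$ with positive Paneitz operator, which is conformally flat near some point and has negative mass there.
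\end{theo}

\begin{proof}
We rely on the next lemma, whose proof takes up the rest of the section.

\begin{lemm}\label{closing}
There is $c>0$ such that, for all large $L$, there are a manifold $X$ as above and a $c$-coercive metric on $N_L=X\times T^2$ containing an isometric copy of the ball $B(p,L/2)\subset Z$.
\end{lemm}

Fix a function $G_0$, supported in a small ball around $p\in Z$, such that $f:=\delta_p-PG_0$ is smooth. The Green function of $N_L$ is $G_0+w_L$, where $Pw_L=f$. By coercivity, $\|w_L\|_{H^2}\leq c^{-1}\|f\|_2$. By elliptic regularity, a subsequence of $(w_L)$ converges smoothly on compact sets to some $w\in H^2(Z)$ with $Pw=f$. The masses of the $N_L$ then converge to the mass of $G_0+w$, which is negative by Proposition \ref{model}.
\end{proof}

Far from $p$, the metric of $N_L$ will be a product. The point of the following lemma is that it requires no information on the spectrum of $X$.

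\begin{lemm}\label{outer}
There are $c,\varepsilon>0$ such that $X\times(\R/\varepsilon\Z)^2$ is $c$-coercive for every closed hyperbolic manifold $X$ of dimension $n-2$.
\end{lemm}

\begin{proof}
Here $\Ric_X=-kg_X$. Let $\lambda\geq0$ and $\mu\geq0$ be eigenvalues of the Laplacians of $X$ and of the torus, and put $x=\lambda-k^2/4$. By (\ref{square}), the corresponding eigenvalue of $P$ is
$$\left(x+\mu-\frac{5k}{4(k+2)}\right)^2+\frac{4k}{k+1}\,x+\frac{k^2}{(k+1)(k+2)^2}.$$
For $\mu=0$, this equals
$$\left(x-\frac{5k}{4(k+2)}+\frac{2k}{k+1}\right)^2+\frac{k^2(k^2-5)}{(k+1)^2(k+2)^2},$$
which is at least $c(1+\lambda)^2$ because $k\geq3$. If $\mu\neq0$, then $\mu\geq4\pi^2/\varepsilon^2$, and the eigenvalue is at least $c(1+\lambda+\mu)^2$ once $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{closing}]
Let $\rho$ be the distance to a point of $\Hyp^{n-2}$, and let $\theta_1,\theta_2\in\R/\Z$. We consider the metric
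\begin{equation}\label{warp}
d\rho^2+\sinh^2\!\rho\;g_{\Sph^k}+f_1(\rho)^2d\theta_1^2+f_2(\rho)^2d\theta_2^2 .
\end{equation}
Fix a smooth function $\psi$ which equals $1$ on $[0,1]$, decreases strictly on $[1,2]$, and vanishes on $[2,\infty)$. For $\rho\leq2L$, we set
$$f_1(0)=L,\qquad \frac{f_1'}{f_1}=t(\rho):=\psi(\rho/L)\tanh\rho,\qquad f_2=\pi.$$
On a long interval $[2L,\rho_1]$, we bring $f_1$ and $f_2$ smoothly to the constant $\varepsilon$ of Lemma \ref{outer}, keeping the derivatives of orders $1$ to $4$ of $\log f_i$ bounded by $1/L$. For $\rho\geq\rho_1$, we set $f_1=f_2=\varepsilon$. We extend $t$ by $0$ beyond $2L$.

Closed hyperbolic manifolds exist in all dimensions \cite{Bor63}, and each has a stably parallelizable finite cover \cite{Sul79}. By residual finiteness, a further finite cover $X$ contains an embedded ball of radius $\rho_1+2L$. We equip $X\times T^2$ with the metric (\ref{warp}) over this ball, and with the product metric elsewhere. For $\rho\leq L$ we have $f_1=L\cosh\rho$, so the first three terms of (\ref{warp}) are the metric of $\Hyp^{n-1}$ in Fermi coordinates around a geodesic. This provides the copy of $B(p,L/2)$.

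The curvature and $Q$ are bounded independently of $L$. We prove coercivity in three overlapping regions, which depend on a small parameter $\eta>0$. The symbol $o(1)$ refers to $L\to\infty$.

\medskip\noindent\emph{The inner region $\{\psi(\rho/L)>1-2\eta\}$.} It is a product $Y\times\R/\pi\Z$, with
$$|\Ric_Y+(n-2)g_Y|+|\Delta\Scal_Y|\leq C\eta+o(1),\qquad \mathrm{div}\,\partial_\rho=k\coth\rho+t\geq n-2-2\eta.$$
We fix $\eta$ so small that, by (\ref{hardy}), Lemma \ref{product}(b) applies for all large $L$.

\medskip\noindent\emph{The outer region,} lying over the complement of the closed ball of radius $\rho_1$. It is coercive by Lemma \ref{outer}.

\medskip\noindent\emph{The middle region $\{\psi(\rho/L)<1-\eta,\ \rho<\rho_1+L\}$.} Here $\rho>L$ and $0\leq t\leq1-\eta$. Put $s_1=k+t$ and $s_2=k+t^2$. The Ricci tensor is diagonal. Up to $o(1)$, its eigenvalues are $-s_2$ along $\partial_\rho$, $-s_1$ along $\Sph^k$, $-ts_1$ along $\theta_1$, and $0$ along $\theta_2$. Hence, up to $o(1)$,
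$$\Scal=-s_2-s_1^2,\qquad|\Ric|^2=s_2^2+s_2s_1^2,\qquad\Delta\Scal=0,\qquad\mathrm{div}\,\partial_\rho=s_1,$$
and $-\Ric(\nabla u,\nabla u)\geq s_2(\partial_\rho u)^2-o(1)|\nabla u|^2$.

Let $u$ be supported in this region. Expanding $\int s_2(\partial_\rho u+\frac{s_1}{2}u)^2\geq0$ gives
$$\int s_2(\partial_\rho u)^2\geq\int\left(\frac{s_2s_1^2}{4}-o(1)\right)u^2.$$
Inserting these estimates in (\ref{square}), we get
$$E(u)\geq\|\Delta u+\alpha_n\Scal\,u\|_2^2+\int B(t)u^2-o(1)\|u\|_{H^2}^2,$$
where, with $D:=1+s_1^2/s_2$,
\begin{align*}
B(t)&=\frac{s_2s_1^2}{n-2}-\frac{n(s_2+s_1^2)^2}{(n-1)^2(n-2)^2}-\frac{(n-4)(s_2^2+s_2s_1^2)}{(n-2)^2}\\
&=\frac{s_2^2\,(n-1-D)\,\big(nD-(n-1)(n-2)\big)}{(n-1)^2(n-2)^2}.
\end{align*}
For $0\leq t<1$ we have $k\leq s_1^2/s_2<k+1$, that is, $n-2\leq D<n-1$. So $B$ has a positive minimum on $[0,1-\eta]$, and the middle region is coercive, uniformly for large $L$.

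\medskip
The widths of the two overlaps are proportional to $L$. Lemma \ref{loc}, applied with cut-off functions of $\rho$, completes the proof.
\end{proof}

\section{Surgery in codimension at least five}\label{surgery}

\subsection{Persistence of repulsiveness}

\begin{theo}\label{surg}
Let $V$ be repulsive, and let $V'$ be obtained from $V$ by a surgery along a sphere $S\simeq\Sph^m$ of codimension $q\geq5$. Then $V'$ has a repulsive metric, which agrees with that of $V$ outside a neighbourhood of $S$.
\end{theo}

\begin{proof}
After rescaling, we may assume that $S$ lies in the interior of $V_1$. Let $g$ be the metric of $V$, and let $\gamma$ be the metric induced on $S$. The framing of $S$, made orthonormal, gives Fermi coordinates near $S$. Let $r=e^{-t}$ be the distance to $S$. Choose a metric $\hat g=\Omega^{4/(n-4)}g$ on $V\setminus S$ which equals $r^{-2}g$ near $S$ and $g$ outside a small tube. As $t\to\infty$,
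\begin{equation}\label{end}
\hat g=dt^2+e^{2t}\gamma+g_{\Sph^{q-1}}+O(e^{-t}),
\end{equation}
with the same bound on each covariant derivative of the error. By (\ref{hardy}) and Lemma \ref{product}(a) with $\tau=1$, the region $\{t>t_0\}$ is coercive for some $t_0$.

Define $\|\cdot\|_{\hat g}$ like $\|\cdot\|_V$, using $\hat g$ in place of $g$. We claim that
\begin{equation}\label{blown}
E_{\hat g}(u)\geq c\|u\|^2_{\hat g}
\end{equation}
for every $u$ which is constant near infinity and vanishes near $S$. Indeed, let $\zeta$ be a cut-off function supported in $\{t>t_0\}$ and equal to $1$ for $t\geq t_0+1$. Then
$$\|\zeta u\|_{\hat g}^2\leq CE_{\hat g}(\zeta u)=CE_g(\zeta\Omega u)\leq C\|\Omega u\|_V^2,\qquad\|(1-\zeta)u\|^2_{\hat g}\leq C\|\Omega u\|_V^2 .$$
Since $V$ is repulsive, $\|\Omega u\|_V^2\leq CE_g(\Omega u)=CE_{\hat g}(u)$. This proves (\ref{blown}).

For $L$ large, we define a metric $g'$ on $V'$ as follows. It equals $\hat g$ outside $\{t>2L\}$. On $[2L,2L+1]$ we cut off the error term in (\ref{end}). For $2L+1\leq t\leq5L$ we take
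$$g'=dt^2+e^{2\varphi(t)}\gamma_t+g_{\Sph^{q-1}}.$$
Here $\varphi(t)=t$ and $\gamma_t=\gamma$ for $t\leq3L$. On $[3L,4L]$, the slope $\varphi'$ decreases from $1$ to $0$ and $\gamma_t$ moves to the round metric, both as fixed smooth functions of $t/L$. They are constant afterwards. At $t=5L$ we attach $D^{m+1}\times\Sph^{q-1}$. The disc carries a fixed metric with round product collar, multiplied by $e^{2\varphi(5L)}$.

Let $\mathcal N$ be the union of $\{L<t\leq5L\}$ and of this cap. Up to an error $O(e^{-L})$ in $C^4$, it is a product $Y\times\Sph^{q-1}$. Consider a part of $Y$ on which $t$ ranges in an interval of length $\sqrt L$. There $\varphi'=\sqrt\tau+o(1)$ for some constant $\tau\in[0,1]$, so that
$$\Ric_Y=-m\tau g_Y+o(1),\qquad\Delta\Scal_Y=o(1),\qquad\mathrm{div}\,\partial_t=m\sqrt\tau+o(1).$$
By (\ref{hardy}), Lemma \ref{product}(a) applies to this part. It also applies, with $\tau=0$, to the union of $\{t>4L\}$ and the cap. By Lemma \ref{loc}, $\mathcal N$ is therefore coercive, uniformly for large $L$.

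Finally, choose $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and with derivatives $O(1/L)$, varying only in $\{L<t<2L\}$, and such that $\chi_2$ is supported in $\mathcal N$ and equals $1$ beyond $t=2L$. Let $u$ be a smooth function on $V'$, constant near infinity. We apply (\ref{blown}) to $\chi_1u$, and the coercivity of $\mathcal N$ to $\chi_2u$. The errors (\ref{ims}) are supported in $\mathcal N\subset V'_2$, so they are $O(1/L)\|u\|^2_{V'}$. Hence $V'$ is repulsive for $L$ large.
\end{proof}

\subsection{Reduction to the sphere}

\begin{proof}[End of the proof of Theorem \ref{negmass}]
Let $n\geq9$, and let $N=X\times T^2$ be given by Theorem \ref{XT}. It bounds the stably parallelizable manifold $X\times\Sph^1\times D^2$, of dimension $n+1\geq10$. A compact stably parallelizable manifold of dimension at least $2j$ can be made $(j-1)$-connected by surgeries in its interior \cite{KM63}. So $N$ bounds a $4$-connected manifold. Removing a disc, we obtain a cobordism $W$ from $\Sph^n$ to $N$ such that the pair $(W,\Sph^n)$ is $4$-connected.

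If a cobordism $W$ is $j$-connected relative to one of its ends, with $j\leq\dim W-4$, then it is built on that end without handles of index at most $j$ \cite{Wal71}. Thus $W$ is built on $\Sph^n$ with handles of index at least $5$. Those of index $n+1$ can be cancelled, since $W$ is connected and $N\neq\emptyset$. Read from $N$, the handles have indices between $1$ and $n-4$. In other words, $\Sph^n$ is obtained from $N$ by surgeries of codimension at least $5$. We may take them disjoint from $p$.

By Proposition \ref{repulsive}, $N\setminus\{p\}$ is repulsive. By Theorem \ref{surg}, $\Sph^n\setminus\{p\}$ then has a repulsive metric, and Proposition \ref{repulsive} gives the result.
\end{proof}

\section{Connected sums along a net}\label{sums}

Theorems \ref{main} and \ref{stable} follow at once from Theorem \ref{negmass} and from the next result, applied to each component of $M$.

\begin{theo}\label{net}
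Let $N$ be a closed connected $n$-manifold with positive Paneitz operator, conformally flat near $p$, and with negative mass at $p$. There is $\Lambda>0$ such that, for every closed connected $n$-manifold $M$, some connected sum $M'=M\#N\#\cdots\#N$ satisfies $\sigma_4(M')\geq\Lambda$.
\end{theo}

Let $V=N\setminus\{p\}$, which is repulsive. We first need a form of repulsiveness on $V_{2R}$ that involves no boundary condition. Let $\mathcal A_r=\{r\leq|x|\leq2r\}$. Given a function $u$, let $a_r$ and $b_r$ be the means of $u$ and $\nabla u$ on $\mathcal A_r$, and put $\ell_r(x)=a_r+b_r\cdot x$. Poincar\'e's inequality gives
\begin{equation}\label{poin}
\int_{\mathcal A_r}r^{-4}(u-\ell_r)^2+r^{-2}|\nabla(u-\ell_r)|^2\leq C\int_{\mathcal A_r}|\nabla^2u|^2 .
\end{equation}
Let $1\leq r\leq R$ be powers of $2$, and let $H=\int_{1\leq|x|\leq2R}|\nabla^2u|^2$. We apply the same inequality to unions of two consecutive dyadic annuli, and sum the resulting geometric series. As $n\geq5$, this yields
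\begin{equation}\label{tele}
|a_r-a_R|^2\leq Cr^{4-n}H,\qquad|b_r-b_R|^2\leq Cr^{2-n}H.
\end{equation}

\begin{lemm}\label{cell}
There are $c,C>0$ such that, for every large power $R$ of $4$ and every $u\in C^\infty(V_{2R})$,
$$\int_{V_{2R}}e(u)\geq c\left(\int_{V_{2R}}|\nabla^2u|^2+\|u\|^2_{H^1(V_2)}+a_R^2\right)-C|b_R|^2.$$
\end{lemm}

\begin{proof}
As in \cite{Kob87}, we cut along a part of the neck which carries little energy. There is a power $r$ of $2$ in $[\sqrt R,R]$ with $\int_{\mathcal A_r}|\nabla^2u|^2\leq CH/\log R$. Let $\tilde u$ be equal to $u$ on $V_r$ and to $\ell_r$ outside $V_{2r}$, interpolated on $\mathcal A_r$ by a cut-off function at scale $r$. By (\ref{poin}),
$$E(\tilde u)\leq\int_{V_r}e(u)+\frac{CH}{\log R}.$$
Fix a smooth function $\zeta$ equal to $0$ on $V_1$ and to $1$ outside $V_2$. The function $\tilde u-\zeta\,b_r\cdot x$ is constant near infinity, and $\|\zeta\,b_r\cdot x\|_V\leq C|b_r|$. Since $V$ is repulsive and $E$ is bounded,
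$$E(\tilde u)\geq c\|\tilde u\|_V^2-C|b_r|^2.$$
We combine these two inequalities and add the integral of $e(u)=|\nabla^2u|^2$ over $V_{2R}\setminus V_r$:
$$\int_{V_{2R}}e(u)\geq c\left(\int_{V_{2R}}|\nabla^2u|^2+\|u\|^2_{H^1(V_2)}\right)-C|b_r|^2-\frac{CH}{\log R}.$$
By (\ref{tele}), $|b_r|^2\leq2|b_R|^2+CR^{(2-n)/2}H$ and $a_R^2\leq C\big(\|u\|^2_{H^1(V_2)}+H\big)$. For $R$ large the negative multiples of $H$ are absorbed, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{net}]
Let $R$ be a large power of $4$, to be fixed in terms of $V$. Take any metric on $M$ and multiply it by a very large constant. Choose a maximal $10R$-separated set $\{x_i\}$. Using normal coordinates and a cut-off function in $B(x_i,4R)$, make the metric Euclidean on each $B(x_i,3R)$. The resulting metric is $\varepsilon$-close in $C^4$ to a Euclidean one on every ball of radius $100R$, and $\varepsilon\to0$ as the constant tends to infinity. We replace each ball $B(x_i,2R)$ by a copy $V^i_{2R}$ of $V_{2R}$. This gives a smooth metric on $M'=M\#N\#\cdots\#N$.

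We claim that, for $\varepsilon$ small, every $v\in C^\infty(M)$ satisfies
\begin{equation}\label{netpoin}
\int_MR^{-4}v^2+R^{-2}|\nabla v|^2\leq C\left(\int_M|\nabla^2v|^2+R^{n-4}\sum_iv_i^2\right),
\end{equation}
where $v_i$ is the mean of $v$ on $B(x_i,R)$ and $C$ depends only on $n$. By scaling we may take $R=1$. By bounded overlap, it suffices to prove the inequality on each ball $B(x_j,100)$, with the sum restricted to $x_i\in B(x_j,99)$. If this failed, Rellich's theorem would give, in the limit $\varepsilon\to0$, a nonzero affine function on the Euclidean ball $B(0,100)$ whose zero set comes within distance $10$ of every point of $B(0,80)$. This is impossible, and (\ref{netpoin}) is proved.

Now let $u\in C^\infty(M')$. Let $\ell^i=a^i+b^i\cdot x$ be the affine function $\ell_R$ associated with $u$ in the $i$-th copy, and put
$$\mathcal D:=\int_{M'}|\nabla^2u|^2+\sum_i\left(\|u\|^2_{H^1(V_2^i)}+(a^i)^2\right).$$
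Define $v$ on $M$ by $v=u$ outside the balls $B(x_i,2R)$ and $v=\ell^i$ on $B(x_i,R)$, interpolating with a cut-off function at scale $R$. Then $v_i=a^i$, and $\int_M|\nabla^2v|^2\leq C\mathcal D$ by (\ref{poin}). So (\ref{netpoin}) gives
$$\sum_i|b^i|^2\leq CR^{-n}\int_M|\nabla v|^2\leq CR^{-2}\mathcal D,\qquad\int_Mv^2+|\nabla v|^2\leq CR^n\mathcal D.$$
Outside the copies $V^i_{2R}$ we have $e(u)\geq|\nabla^2u|^2-C\varepsilon(|\nabla v|^2+v^2)$. Adding the inequalities of Lemma \ref{cell}, we obtain
$$E(u)\geq\big(c-CR^{-2}-C\varepsilon R^n\big)\mathcal D,$$
where $c$ and $C$ depend only on $V$. We fix first $R$ and then $\varepsilon$ so that $E(u)\geq\frac c2\mathcal D$.

The quantity $\mathcal D$ controls $\|u\|_{H^2(M')}^2$: outside the copies by the estimate on $v$, and inside them by Poincar\'e's inequality on the fixed manifold $V_{2R}$. Finally, the curvature and the injectivity radius of $M'$ are controlled in terms of $V$ alone. The same is then true of the constant in the Sobolev embedding $H^2(M')\subset L^{2n/(n-4)}(M')$. Hence $E(u)\geq\Lambda\|u\|^2_{L^{2n/(n-4)}}$, with $\Lambda>0$ independent of $M$.
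\end{proof}

\end{document}
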